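\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{Lem}{Lemma}
\newtheorem{Cor}{Corollary}
\theoremstyle{definition}
\newtheorem{Def}{Definition}

\newcommand{\eps}{\epsilon}
\newcommand{\Ot}{\tilde O}
\newcommand{\LW}{2^{\Omega(\sqrt{\log n})}}

\title{Decremental APSP in Directed Graphs Below the Cubic Bound,\\ and Its Equivalence with OMv}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study all-pairs shortest paths (APSP) in a directed $n$-vertex graph whose edges are deleted online. In dense graphs, the known data structures all take $n^3$ total time up to logarithmic factors, whether they maintain exact distances, approximate distances or just reachability. Henzinger et al.\ [STOC'15] showed that a truly subcubic bound would give a truly subcubic algorithm for online Boolean matrix-vector multiplication (OMv). We prove the converse, and use the reduction to get below the cubic bound.
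\begin{itemize}
\item We maintain \emph{exact} distances in total time $n^3/\LW$, with query time $O(n^\eta)$ for any constant $\eta>0$. For integer weights in $[1,W]$ the total time grows by a factor $W$.
\item With constant query time, we maintain the transitive closure and exact single-source distances in total time $n^3/\LW$, and $(1+\eps)$-approximate weighted APSP in $1/\eps$ times that.
\item Each of these four problems has a truly subcubic data structure \emph{if and only if} OMv has a truly subcubic algorithm. In the cell-probe model all four are truly subcubic unconditionally.
\end{itemize}
The data structures are randomized and work against an adaptive adversary. Their common core is a method for maintaining Boolean and min-plus matrix products while single entries of the factors change monotonically.
\end{abstract}

\section{Introduction}

The oldest tool for shortest paths under edge deletions is the Even--Shiloach tree \cite{ES81}, which maintains exact distances from one source in $O(mn)$ total time. Decades of work have shown that, in dense graphs, a cubic budget buys much more: it suffices for exact distances between all pairs, even deterministically \cite{BHS02,EFGW21}. No result has gone the other way and lowered the budget by more than logarithmic factors, not even for all-pairs reachability.

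The usual explanation is a reduction from online matrix-vector multiplication \cite{HKNS15}. That explanation is incomplete in two respects. OMv itself can be solved faster than $n^3$ by a factor exceeding every polylogarithm \cite{LW17}, yet the graph problems have not benefited from this. Moreover, a reduction in one direction leaves open that the graph problems are cubic for reasons unrelated to OMv. This paper settles both points.

\subsection{Problem Definition}

The input is a directed graph $G=(V,E)$ with $n$ vertices and initially $m$ edges, either unweighted or with integer weights in $[1,W]$, where $W\le n^{O(1)}$. An adversary interleaves edge deletions with queries. In \emph{exact APSP}, a query $(u,v)$ asks for the current distance $d_G(u,v)$. In \emph{$(1+\eps)$-approximate APSP}, it asks for a value in $[d_G(u,v),(1+\eps)d_G(u,v)]$. In \emph{transitive closure}, it asks whether $d_G(u,v)$ is finite. In \emph{exact SSSP}, the graph is unweighted and $u$ is a fixed source.

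The \emph{total update time} includes preprocessing and all deletions. An \emph{adaptive} adversary sees each answer before choosing its next operation, whereas an \emph{oblivious} one commits to all operations in advance.

In the \emph{OMv} problem, an algorithm receives an $n\times n$ Boolean matrix $M$ and then $n$ Boolean vectors, one at a time. It has to output the Boolean product of $M$ with each vector before the next one arrives. It may err with probability $1/3$. A bound is \emph{truly subcubic} if it is $O(n^{3-\delta})$ for a constant $\delta>0$. The OMv conjecture \cite{HKNS15} says that OMv has no truly subcubic algorithm.

\subsection{Prior Work}

For exact APSP in unweighted graphs, Baswana, Hariharan and Sen \cite{BHS02} obtained $\Ot(n^3)$ total update time using random hitting sets. Evald, Fredslund-Hansen, Probst Gutenberg and Wulff-Nilsen \cite{EFGW21} matched this deterministically. They also observed that the distance matrix can change $\Omega(n^3)$ times, so that no data structure storing it can be faster. If queries may take $\Ot(q)$ time with $q\le\sqrt n$, a standard combination of Even--Shiloach trees and sampled vertices gives total time $\Ot(mn^2/q)$. This is subcubic only if $q$ exceeds the average degree.

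The transitive closure can be maintained in $O(mn)$ total time \cite{RZ08,Lac13}. Bernstein \cite{Ber16} reached $\Ot(mn/\eps)$ for approximate APSP against an oblivious adversary. Data structures for adaptive adversaries were given in \cite{KL20,EFGW21}. The recent deterministic approximate SSSP data structure of Cui, Li, Miao and Wang \cite{CLMW26}, run from every source, takes $m^{1+o(1)}n/\eps$ time. All these bounds are at least cubic for $m=\Theta(n^2)$.

Henzinger, Krinninger, Nanongkai and Saranurak \cite{HKNS15}, following Roditty and Zwick \cite{RZ04}, reduced OMv to each of our four problems. Larsen and Williams \cite{LW17} solved OMv in time $n^3/\LW$, and with truly subcubically many cell probes. The closest work on reductions \emph{to} OMv is that of Hu and Polak \cite{HP24}, who showed that several non-Boolean variants of OMv are equivalent to it, and of Liu \cite{Liu24}, who related dynamic approximate matching and vertex cover to OMv and its variants. Appendix~\ref{sec:related} has further references.

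\subsection{Our Contributions}

Our first result passes the cubic bound of \cite{BHS02,EFGW21} for exact distances. It avoids their $\Omega(n^3)$ barrier by storing only part of the distance matrix.

\begin{theorem}\label{thm:exact}
For every constant $\eta>0$ there is a data structure for decremental exact APSP in directed graphs with integer weights in $[1,W]$ that has total update time $n^3W/\LW$ and query time $O(n^\eta)$. The answers are correct and the time bound holds w.h.p.\ against an adaptive adversary.
\end{theorem}

More generally, we get query time $\Ot(q^2)$ and total time $\Ot(n^3W/2^{\Omega(\sqrt{\log q})})$ for any $q\le n$. Hence query time $n^{o(1)}$ is already enough to save more than any polylogarithm. For the other three problems, the entire output can be stored.

\begin{theorem}\label{thm:explicit}
In a directed graph undergoing edge deletions, the following can be maintained explicitly, and hence with constant query time:
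\begin{enumerate}
\item $(1+\eps)$-approximate distances between all pairs, for weights in $[1,n^{O(1)}]$ and $1/n\le\eps\le1$, in total time $\eps^{-1}n^3/\LW$;
\item the transitive closure, in total time $n^3/\LW$;
\item exact distances from one source in an unweighted graph, in total time $n^3/\LW$.
\end{enumerate}
The answers are correct and the time bounds hold w.h.p.\ against an adaptive adversary.
\end{theorem}

To our knowledge, these are the first bounds for any of the four problems that are below $n^3$ by more than a polylogarithmic factor in dense graphs. In particular, the third item improves on the Even--Shiloach tree there. Our last theorem identifies exactly what a polynomial improvement requires.

\begin{theorem}\label{thm:equiv}
If OMv has a truly subcubic algorithm, then Theorems~\ref{thm:exact} and~\ref{thm:explicit} hold with $\LW$ replaced by $n^{\Omega(1)}$. Conversely, OMv has a truly subcubic algorithm if any one of the four problems can be solved in unweighted graphs, even against an oblivious adversary, with total update time $O(n^{3-\delta})$ and query time $O(n^{1-\delta})$ for a constant $\delta>0$.
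\end{theorem}

The converse direction is from \cite{HKNS15}, and the forward direction is new. Together they show that, as far as truly subcubic time is concerned, exact distances against an adaptive adversary are no harder than reachability against an oblivious one. Our method also rules out a cubic lower bound of an information-theoretic kind.

\begin{Cor}\label{cor:cell}
In the cell-probe model, Theorems~\ref{thm:exact} and~\ref{thm:explicit} hold unconditionally with $\LW$ replaced by $n^{\Omega(1)}$.
\end{Cor}

Table~\ref{tab:results} compares the bounds. Our unconditional saving on a word RAM is subpolynomial, and Theorem~\ref{thm:explicit} improves on the $mn$-type bounds only when $m$ is within a subpolynomial factor of $n^2$. Our data structures are Monte Carlo, and they report distances rather than paths.

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|l|l|l|l|}
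\hline
Problem & Total update time & Query time & Reference\\ \hline
exact APSP, unweighted & $\Ot(n^3)$ & $O(1)$ & \cite{BHS02,EFGW21}\\
 & $n^3/\LW$ & $O(n^\eta)$ & Theorem~\ref{thm:exact}\\ \hline
$(1+\eps)$-APSP & $\Ot(mn/\eps)$, oblivious & $O(1)$ & \cite{Ber16}\\
 & $m^{1+o(1)}n/\eps$ & $O(1)$ & \cite{CLMW26}\\
 & $\eps^{-1}n^3/\LW$ & $O(1)$ & Theorem~\ref{thm:explicit}\\ \hline
transitive closure & $O(mn)$ & $O(1)$ & \cite{RZ08,Lac13}\\
 & $n^3/\LW$ & $O(1)$ & Theorem~\ref{thm:explicit}\\ \hline
exact SSSP & $O(mn)$ & $O(1)$ & \cite{ES81}\\
 & $n^3/\LW$ & $O(1)$ & Theorem~\ref{thm:explicit}\\ \hline
\end{tabular}
\caption{\label{tab:results}Earlier and new bounds for decremental directed graphs.}
\end{table}

\subsection{Overview}

As in \cite{BHS02}, distances along paths of up to $3k/2$ edges are obtained from those along paths of up to $k$ edges by a min-plus product over $\Ot(n/k)$ sampled vertices. In an unweighted graph, each entry of the factors increases up to $k$ times. The product therefore costs $\Ot(n^2\cdot(n/k)\cdot k)=\Ot(n^3)$ at every scale, and it is this cost that we have to lower.

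The difficulty is one of granularity. An OMv algorithm gains only when it is handed a whole vector. Our factors change one entry at a time, and each change to the product must be detected immediately, since it is an input to the next scale.

\paragraph{Listing.}
We use OMv through a single operation, which lists the ones in a given submatrix of an $N\times N$ matrix. For a parameter $g$ it takes time $N^2/g$, plus $g^{O(1)}$ for each reported entry. The operation is thus cheap if the submatrix is sparse enough. It can be obtained from any truly subcubic OMv algorithm, and unconditionally from the technique of \cite{LW17}.

\paragraph{Boolean products.}
An entry $(u,v)$ of a Boolean product stays $1$ as long as it has a \emph{witness}, an index $h$ with $A[u,h]=B[h,v]=1$. If it has more than $N/t$ witnesses, we can ignore it for about $N/t$ deletions in row $u$ and column $v$. Once it has fewer, we would like to list them all and keep a counter. This plan requires $t$ listing calls per row, so it needs $g\gg t$. But the submatrices have density $1/t$, so paying for the reported entries needs $g^{O(1)}\ll t$.

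We resolve this conflict with \emph{guards}. A pair with few witnesses tries to reserve $s$ of them for itself, so that no other pair in its row or column uses them as guards. If it succeeds, the adversary must spend $s$ deletions on this pair alone to remove them, which pays for handling it by brute force. If it fails, then almost all its witnesses are already reserved. The unreserved ones are then so sparse that we can afford to list them right away with a large $g$. Finally, when a row or column has many reserved indices, it also has many guarded pairs, and we list these together with a small $g$. That happens only $O(s^2)$ times per row on average, independently of $t$.

\paragraph{Min-plus products.}
We compare each row and column with an occasionally renewed snapshot. For a pair of snapshots, the only indices that are expensive to track are those whose sums lie in a narrow window near the minimum. If there are many, a random \emph{pivot} index is among them. Subtracting the pivot entries, as in Fredman's trick \cite{Fre76}, turns membership in the window into near-equality of a row key and a column key. Frequent keys are handled by Boolean products and rare keys by scanning. Pivots and the frequent/rare distinction come from algorithms for static products \cite{Mat91,BGSV16,CVX23} and were used by Hu and Polak \cite{HP24} for a fixed matrix and online vectors. Here both factors change entry by entry, and different rows and columns may change at very different rates.

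\section{Definitions and Notation}

We use a word RAM with $\Theta(\log n)$-bit words. Logarithms are binary, and $\Ot$ hides factors polylogarithmic in $n$. An event holds \emph{w.h.p.} if its probability is at least $1-n^{-c}$, for a constant $c$ of our choice. These conventions refer to $n$ also when a subproblem has a smaller size $N$. Every data structure receives $n^{O(1)}$ operations. We write $[N]=\{1,\dots,N\}$, and $[\![\mathcal E]\!]$ is $1$ if $\mathcal E$ holds and $0$ otherwise.

The min-plus product is $(A\star B)[u,v]=\min_h(A[u,h]+B[h,v])$. A \emph{line} is a row of the left factor or a column of the right factor. A \emph{deletion} in a Boolean matrix changes a $1$ to a $0$. To \emph{maintain} a product means to store it and to report the changed entries after each update. Reported sets are always sorted, which costs a logarithmic factor.

With this convention, the correct outputs of each of our data structures are determined by the operations it has received. The next standard observation therefore lets us assume an oblivious adversary in each analysis, and still use each data structure as a black box in the next one.

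\begin{Lem}\label{lem:adaptive}
Suppose that the correct outputs of a data structure are determined by the operations so far. If on every fixed sequence it is w.h.p.\ correct and within its time bound, then the same holds against an adaptive adversary.
\end{Lem}
\begin{proof}
Fix the adversary's random bits, and consider the sequence it generates when all answers are correct. This sequence is independent of the data structure's random bits. W.h.p.\ the data structure is correct and within its time bound on it, and in that event it is the sequence that actually occurs.
\end{proof}

We also need fast rectangular matrix multiplication.

\begin{Lem}[\cite{Cop82}; see also \cite{Wil14}]\label{lem:rect}
For $r\le k^{0.1}$, a $k\times r$ matrix and an $r\times k$ matrix over $\mathbb F_2$ can be multiplied in time $k^2\log^{O(1)}k$.
\end{Lem}

\section{Listing the Ones of a Submatrix}

A \emph{listing structure} stores an $N\times N$ Boolean matrix. An update sets one entry to $0$ or $1$. A call $\textsc{List}(X,Y)$, for $X,Y\subseteq[N]$, reports all ones in $X\times Y$.

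\begin{Def}
A nondecreasing function $\sigma$ with $1\le\sigma(N)\le N^{1/6}$ is a \emph{speed-up} if there is an integer constant $\kappa\ge1$ such that the following holds. For all $N\le n$ and all integers $1\le g\le\sigma(N)$, some listing structure w.h.p.\ processes $U$ updates and $Q$ calls, which report $Z$ entries in total, correctly and in time
\begin{equation}\label{eq:list}
\Ot\big((N^2+U)\sqrt N+QN^2/g+g^\kappa Z\big).
\end{equation}
We call $g$ the \emph{parameter} of this structure.
\end{Def}

Scanning the matrix achieves \eqref{eq:list} for $g=1$, so below we assume $g\ge2$. We pad matrices with zeros whenever a block size does not divide $N$.

\begin{Lem}\label{lem:blackbox}
If OMv can be solved in time $O(n^{3-\delta})$ with $0<\delta\le1$, then $N^{\delta/6}$ is a speed-up.
\end{Lem}
\begin{proof}
Split the matrix into $b\times b$ blocks, where $b=\lceil g^{1/\delta}\rceil=O(N^{1/6})$. On the transpose of each block, run $O(\log n)$ independent copies of the OMv algorithm and take majority votes. Restart the copies when they have processed $b$ vectors, and also whenever an entry of the block changes. There are $O((N/b)^2(1+Q/b)+U)$ starts, and each accounts for $\Ot(b^{3-\delta})$ time. This gives the first two terms of \eqref{eq:list}.

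For $\textsc{List}(X,Y)$, give each block the indicator vector of its rows in $X$. The answer tells which columns of the block have a one in such a row. Scan those of these columns that belong to $Y$. Each scan takes $O(b)$ time and reports at least one entry, so $\kappa=\lceil1/\delta\rceil$ suffices.
\end{proof}

The next proof is a listing version of the algorithm of Larsen and Williams \cite{LW17}. Like theirs, it uses the polynomial method of Abboud, Williams and Yu \cite{AWY15}. We need it because their theorem, used as a black box, does not make the cost per reported entry polynomial in the saving.

\begin{Lem}\label{lem:whitebox}
For some constant $c>0$, the function $2^{c\sqrt{\log N}}$ is a speed-up. In the cell-probe model, $N^{1/24}$ is a speed-up.
\end{Lem}
\begin{proof}
We take $c\le1/24$, so $g\le N^{1/24}$ in both cases. Let $b\in[N^{1/6},2N^{1/6}]$ be a multiple of $g$, and note that $g^4\le b$. Split the matrix into $b\times b$ blocks and each block into $g\times g$ \emph{tiles}.

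Each block keeps a list $\mathcal R$ of rectangles, a table marking the entries \emph{covered} by these rectangles, and a list $K$ of the covered entries that are ones. Initially, and after any update to the block, $\mathcal R$ and $K$ are empty. The block handles its part $X\times Y$ of a call as follows.
\begin{enumerate}
\item Report the elements of $K$ that lie in $X\times Y$.
\item Find the \emph{open} tiles, which are those containing an uncovered entry of $X\times Y$.
\item Scan the open tiles and report the uncovered ones in $X\times Y$.
\item If more than $b^2/g^3$ tiles were open and at most $b^2/g^4$ entries were reported, add $X\times Y$ to $\mathcal R$, and update the table and $K$ in time $O(b^2)$.
\end{enumerate}
This reports the right entries. Every added rectangle covers more than $b^2/g^3$ new entries. Hence $|\mathcal R|\le g^3$ and $|K|\le g^3\cdot b^2/g^4=b^2/g$.

If at most $b^2/g^3$ tiles are open, steps 1, 3 and 4 take $O(b^2/g)$ time. Otherwise they take $O(b^2)$ time, which we charge either to the added rectangle or, at $O(g^4)$ each, to the reported entries. Between two updates to a block, its rectangles are charged $O(g^3b^2)=O(\sqrt N)$ in total. So \eqref{eq:list} holds with $\kappa=4$ if step 2 takes $\Ot(b^2/g)$ time. In the cell-probe model this is immediate, as it suffices to read $\mathcal R$, $X$ and $Y$, which have size $O(g^3b)=O(b^2/g)$.

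\paragraph{Finding the open tiles:}
Let $x_i,y_j\in\mathbb F_2^{\mathcal R}$ indicate the rectangles that use row $i$ and column $j$, respectively. Put $k=\lceil2\log g\rceil+5$, choose $\rho_1,\dots,\rho_k\in\mathbb F_2^{\mathcal R}$ uniformly at random, and define
\[
P(i,j)=\prod_{l=1}^k\Big(1+\sum_{R\in\mathcal R}\rho_{l,R}\,x_{i,R}\,y_{j,R}\Big)\in\mathbb F_2 .
\]
If $(i,j)$ is uncovered then $P(i,j)=1$. Otherwise $P(i,j)=1$ with probability $2^{-k}$. Expanding the product gives $P(i,j)=\langle\phi_i,\psi_j\rangle$ for vectors of length $r=(|\mathcal R|+1)^k\le2^{O(\log^2g)}$. If $c$ is small enough, then $r\le(b/g)^{0.1}$.

Choose random bits $\xi_i$ and $\zeta_j$, and for each tile $I\times J$ consider
\[
\Big\langle\sum_{i\in I\cap X}\xi_i\phi_i,\ \sum_{j\in J\cap Y}\zeta_j\psi_j\Big\rangle=\sum_{i\in I\cap X}\ \sum_{j\in J\cap Y}\xi_i\zeta_jP(i,j).
\]
For an open tile, the right side is a nonzero bilinear form in $\xi$ and $\zeta$, so it is $1$ with probability at least $1/4$. For any other tile it is $1$ with probability at most $g^22^{-k}\le1/32$. By Lemma~\ref{lem:rect}, all these values can be computed in time $\Ot(br+(b/g)^2)=\Ot(b^2/g)$. Repeating $O(\log n)$ times identifies the open tiles w.h.p.
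\end{proof}

From now on, $\sigma$ is an arbitrary speed-up and $\kappa$ is its constant.

\section{Maintaining Boolean Products}

\begin{Lem}\label{lem:bool}
There is a constant $c_1>0$ such that, for all $N\le n$ and all integers $1\le s\le\sigma(N)^{c_1}$, the Boolean product of two $N\times N$ matrices undergoing deletions can w.h.p.\ be maintained in total time $\Ot(N^3/s)$.
\end{Lem}

By splitting into blocks, an $\alpha N\times\beta N$ by $\beta N\times\gamma N$ product can then be maintained in time $\Ot(\alpha\beta\gamma N^3/s)$ for integers $\alpha,\beta,\gamma\ge1$. We only need to count, for each output entry, the block products in which it is $1$.

\begin{proof}
If $s<4$, keep the number of witnesses of every output entry, in $O(N^3)$ total time. Otherwise, set
\[
g_1=s^3,\qquad t_1=s\,g_1^\kappa,\qquad g_2=s\,t_1,\qquad t_2=s\,g_2^\kappa .
\]
Choose $c_1=1/(1+\kappa(2+3\kappa))$. Then all of these parameters are at most $\sigma(N)\le N^{1/6}$.

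Let the factors be $A$ and $B$. For a row $u$ and a column $v$, put $A_u=\{h:A[u,h]=1\}$ and $B_v=\{h:B[h,v]=1\}$. The witness set $\mathcal W(u,v)=A_u\cap B_v$ only shrinks over time. The data structure treats rows and columns symmetrically, and we describe its procedures for rows.

\paragraph{The data structure:}
Between updates, each pair $(u,v)$ is in one of three states.
\begin{itemize}
\item It is \emph{heavy}. We store nothing for it.
\item It is \emph{guarded}. We store a nonempty set of at most $s$ current witnesses, called its \emph{guards}.
\item It is \emph{listed}. We store all of $\mathcal W(u,v)$.
\end{itemize}
A fourth state, \emph{pending}, occurs only inside the procedure \textsc{Inspect} below. Pairs start out heavy and move only forward in the order heavy, pending, guarded, listed, possibly skipping the guarded state. For each stored witness $h$ of $(u,v)$, the entries $A[u,h]$ and $B[h,v]$ point to its record. Thus the record can be removed in constant time when either entry is deleted.

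Each line $x$ has a set $K(x)\subseteq[N]$ of \emph{reserved} indices, initially empty. The \emph{free} witnesses of a pair form the set
\[
\mathcal F(u,v)=\mathcal W(u,v)\setminus(K(u)\cup K(v)).
\]
Let $\hat B$ be the matrix whose column $v$ is the indicator vector of $B_v\setminus K(v)$. We keep $B$ in a listing structure with parameter $g_1$, and $\hat B$ in one with parameter $g_2$. Two more listing structures serve the column procedures in the same way.

\medskip\noindent
$\textsc{Flush}(u)$. Let $Y$ be the set of columns $v$ for which $(u,v)$ is pending or guarded. Call $\textsc{List}(A_u,Y)$ on $B$, and use the result to make all these pairs listed. Set $K(u)=\emptyset$.

\medskip\noindent
$\textsc{Inspect}(u)$.
\begin{enumerate}
\item For each heavy pair $(u,v)$, sample $\Theta(t_1\log n)$ indices independently and uniformly. Make the pair pending if less than a $3/(2t_1)$ fraction of the samples are witnesses.
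\item Go through the pairs $(u,v)$ that are pending when their turn comes. Sample $\Theta(st_2\log n)$ indices. If the sample contains $s$ distinct free witnesses, make the pair guarded with these $s$ guards, and add the guards to $K(u)$ and $K(v)$. Then flush each of $u$ and $v$ whose reserved set has reached size $N/s$.
\item Let $Y$ be the set of columns $v$ for which $(u,v)$ is still pending. Call $\textsc{List}(A_u\setminus K(u),Y)$ on $\hat B$, which gives $\mathcal F(u,v)$ for all $v\in Y$. Find the other witnesses of each such pair by scanning $K(u)\cup K(v)$, and make the pair listed.
\end{enumerate}

At the start we inspect every row. When an entry is deleted, we update the listing structures and remove the affected witness records. If a guarded pair loses its last guard, we scan all $N$ indices and make it listed. A line is inspected after every $\lfloor N/(4t_1)\rfloor$ deletions in it. The product entry $(u,v)$ is $0$ exactly when the pair is listed with an empty list.

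\paragraph{Correctness:}
By a Chernoff bound, w.h.p.\ every pair that stays heavy in step 1 has at least $N/t_1$ witnesses, and every pair that becomes pending has at most $2N/t_1$. We assume this from now on.

A heavy pair is tested whenever its row or its column is inspected. Since its last test it has therefore lost at most $N/(2t_1)$ witnesses, so it still has one. A guarded pair has a witness by definition, and the lists of listed pairs are complete. Hence the output is correct.

\paragraph{Running time:}
We first establish two facts.

\emph{(i) A deletion removes a guard from at most one guarded pair.} While $(u,v)$ is guarded, its guards remain in $K(u)$, because the flush that empties $K(u)$ also makes the pair listed. New guards in row $u$ are chosen outside $K(u)$. So the guarded pairs of a row have disjoint guard sets, and the same holds for columns.

\emph{(ii) W.h.p., every pair handled in step 3 has at most $N/t_2$ free witnesses.} Suppose that a pair has more than $N/t_2\ge2s$ free witnesses when its turn comes in step 2. Until $s$ of them have been found, each sample is a new one with probability at least $1/(2t_2)$. So w.h.p.\ the pair becomes guarded. If a pair is still pending in step 3, then neither of its lines has been flushed since its turn. Both reserved sets have thus only grown, and $\mathcal F(u,v)$ has only shrunk.

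There are at most $2N^2$ deletions, hence $O(Nt_1)$ inspections. Each pair becomes pending at most once. So sampling takes $\Ot(N^2t_1^2+N^2st_2)$ time.

Reserved sets receive at most $2sN^2$ insertions. Each flush removes at least $N/s$ indices, so there are at most $2s^2N$ flushes. The listing structures receive $O(sN^2)$ updates, which together with initialization cost $\Ot(sN^{2.5})$. All bounds so far are $\Ot(N^3/s)$, because the parameters are at most $N^{1/6}$.

Each pair occurs in at most one call to \textsc{List}. In a flush it contributes at most $2N/t_1$ reported entries. By \eqref{eq:list}, the flushes cost
\[
\Ot\Big(s^2N\cdot\frac{N^2}{g_1}+g_1^\kappa\cdot N^2\cdot\frac N{t_1}\Big)=\Ot(N^3/s).
\]
By (ii), and since reserved sets have size less than $N/s$ in step 3, that step costs
\[
\Ot\Big(Nt_1\cdot\frac{N^2}{g_2}+g_2^\kappa\cdot N^2\cdot\frac N{t_2}+N^2\cdot\frac Ns\Big)=\Ot(N^3/s)
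\]
in total. By (i), at most $2N^2/s$ pairs lose all their guards, and each costs $O(N)$. Finally, we create $O(N^3/t_1+sN^2)$ witness records and remove each at most once. The total time is $\Ot(N^3/s)$.
\end{proof}

\section{Maintaining Min-Plus Products}

\begin{Lem}\label{lem:minplus}
There is a constant $c_2>0$ such that the following holds for all $N\le n$ and all integers $1\le D\le n^{O(1)}$. Let $A$ be an $n\times N$ matrix and $B$ an $N\times n$ matrix with entries in $\{0,\dots,D,\infty\}$, undergoing increases of single entries. Then $C=A\star B$ can w.h.p.\ be maintained in total time $\Ot(n^2ND/\sigma(N)^{c_2})$.
\end{Lem}
\begin{proof}
Let $c_2=c_1/14$ and $s=\lfloor\sigma(N)^{c_2}\rfloor$. Splitting the rows of $A$ and the columns of $B$ into groups of $N$, it suffices to handle two $N\times N$ matrices in time $\Ot(N^3D/s)$.

Replace $\infty$ by $2D+1$, and read outputs above $2D$ as $\infty$. After renaming $D$, all entries are integers in $[0,D]$. We split each increase into unit \emph{increments}, of which there are at most $2N^2D$.

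If $s<4$, we keep a heap of $N$ sums for each output entry, in $\Ot(N^3D)$ total time. Otherwise, set
\[
\Delta=s^4,\qquad r=s^5,\qquad k=\lceil N/s\rceil .
\]
All Boolean products below are maintained by Lemma~\ref{lem:bool} with $s^{14}$ in place of $s$. Note that $s^{14}\le N^{1/6}$.

Suppose first that $D\le\Delta$. For each $\ell\in\{0,\dots,2D\}$, use a Boolean product with inner indices $(h,\theta)\in[N]\times\{0,\dots,D\}$ and factors $[\![A[u,h]\le\ell-\theta]\!]$ and $[\![B[h,v]\le\theta]\!]$. Its entry $(u,v)$ is $[\![C[u,v]\le\ell]\!]$. The time is $\Ot(D^2N^3/s^{14}+N^2D^3)=\Ot(N^3D/s)$. From now on, $D>\Delta$.

\paragraph{Snapshots and epochs:}
Each line has a \emph{snapshot}, a copy of the line from an earlier time. An entry has \emph{drifted} if it exceeds its value in the snapshot by more than $\Delta$. We store the drifted entries of each line. When there are $k$ of them, the line is \emph{renewed} by taking a fresh snapshot.

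Time is divided into \emph{epochs}. At the start of an epoch, all lines take fresh snapshots, which we call \emph{original}. When the $\lceil N/s^2\rceil$-th renewal of an epoch is due, the next epoch starts instead. A renewal becomes due only after at least $\Delta N/s$ increments in that line since its last snapshot. So the number of epochs is
\[
T\le1+\frac{2N^2D}{(\Delta N/s)(N/s^2)}=O(D/s).
\]

A \emph{session} of a pair $(u,v)$ is a maximal time interval during which $u$ and $v$ keep their snapshots. An epoch has at most $2N^2$ sessions. In at most $N^2/s^4$ of them, neither snapshot is original.

Consider a session with row snapshot $a$ and column snapshot $b$. Let $\mu$ be the $2k$-th smallest of the $N$ values $a_h+b_h$. At any time, fewer than $2k$ indices $h$ have a drifted entry in $u$ or $v$. Hence, throughout the session,
\begin{equation}\label{eq:window}
C[u,v]\le\mu+2\Delta .
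\end{equation}
Call $h$ \emph{low} if $a_h+b_h<\mu$, and \emph{close} if $\mu\le a_h+b_h\le\mu+2\Delta$. There are fewer than $2k$ low indices.

\paragraph{Pivots and markers:}
At the start, sample a set $\Pi$ of $\Theta(s\log n)$ random indices. If a session has a close index in $\Pi$, choose one as its \emph{pivot}. The snapshots are determined by the updates. So w.h.p.\ every session without a pivot has fewer than $N/s$ close indices.

For $p\in\Pi$ and $h\in[N]$, the \emph{$(p,h)$-key} of a row snapshot $a$ is $a_p-a_h$, and that of a column snapshot $b$ is $b_h-b_p$. If $p$ and $h$ are both close in a session, then the keys of its two snapshots differ by at most $2\Delta$.

At the start of each epoch, and for each $(p,h)$, sort the $2N$ keys of the original snapshots. Declare every $\lceil N/r\rceil$-th of them a \emph{marker}. There are at most $2r$ markers, and an interval without a marker contains the keys of at most $N/r$ original snapshots. Let $\Theta(p,h)$ be the set of integers within distance $5\Delta$ of a marker, so that $|\Theta(p,h)|=O(r\Delta)$.

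In a session with pivot $p$, a close index $h$ is \emph{covered} if some $(p,h)$-marker is within distance $4\Delta$ of $b_h-b_p$. In a session without a pivot, all close indices are uncovered.

We claim that, summed over the sessions of one epoch that have a pivot, the number of uncovered close indices is
\begin{equation}\label{eq:uncovered}
O\big(|\Pi|N^3/r+N^3/s^4\big)=\Ot(N^3/s^4).
\end{equation}
To see this, fix $p$, $h$ and one of the at most $4N$ snapshots of the epoch, and let $z$ be its $(p,h)$-key. Consider the sessions with pivot $p$ that use this snapshot and in which $h$ is close and uncovered. In each of them, the key of the other snapshot lies in $J=[z-2\Delta,z+2\Delta]$. If there is such a session at all, then $J$ lies within distance $4\Delta$ of its column key, so $J$ contains no marker. Hence the other snapshot is original in at most $N/r$ of these sessions. Summing over $p$, $h$ and the fixed snapshot accounts for all sessions with an original snapshot, and gives the first term. Each of the remaining $N^2/s^4$ sessions contributes at most $N$. This proves \eqref{eq:uncovered}.

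\paragraph{The Boolean products:}
For each epoch and each $p\in\Pi$, we maintain a Boolean product $C_p$ of matrices $A_p$ and $B_p$. The rows are the pairs $(a,\lambda)$, where $a$ is a row snapshot of the epoch and $\lambda\in[-2\Delta,2\Delta]$ is an integer. The columns are the column snapshots $b$ of the epoch. The inner indices are the pairs $(h,\theta)$ with $\theta\in\Theta(p,h)$. While $a$ is the snapshot of $u$ and $b$ is the snapshot of $v$, we keep
\[
A_p[(a,\lambda),(h,\theta)]=[\![A[u,h]\le a_p+\lambda-\theta]\!],\qquad
B_p[(h,\theta),b]=[\![B[h,v]\le b_p+\theta]\!].
\]
These conditions use the current entries of $A$ and $B$, so increments cause only deletions. We set aside all-ones rows and columns for the at most $N/s^2$ snapshots that are taken later in the epoch. When such a snapshot is taken, we bring them into the above form by deletions. Rows and columns of superseded snapshots are left alone.

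In a session with pivot $p$, consider an integer $\ell\in[\mu,\mu+2\Delta]$. Since $p$ is close, $\lambda=\ell-a_p-b_p$ lies in $[-2\Delta,2\Delta]$. We call $C_p[(a,\lambda),b]$ the \emph{bit for $\ell$}. It has two properties.
\begin{itemize}
\item[(a)] If the bit is $1$, then $C[u,v]\le\ell$. This follows by adding the two inequalities above.
\item[(b)] If $h$ is covered, $B[h,v]$ has not drifted, and $A[u,h]+B[h,v]\le\ell$, then the bit is $1$. Indeed, $\theta=B[h,v]-b_p$ is within $\Delta$ of $b_h-b_p$, so $\theta\in\Theta(p,h)$, and $(h,\theta)$ is a witness.
\end{itemize}

\paragraph{Maintaining the output:}
Each pair $(u,v)$ has a \emph{level} $\ell$, initially $0$, which is its output value. We keep the invariant $\ell\le C[u,v]$. The following procedure finds a certificate that $C[u,v]\le\ell$.
\begin{enumerate}
\item If the session has a pivot, $\ell\ge\mu$, and the bit for $\ell$ is $1$, then stop with this bit as the certificate.
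\item Otherwise, scan the low indices and the indices with a drifted entry in $u$ or $v$. If $\ell\ge\mu$, also scan the uncovered close indices. Let $\mathcal W$ be the set of scanned $h$ with $A[u,h]+B[h,v]\le\ell$.
\item If $\mathcal W\ne\emptyset$, stop with $\mathcal W$ as the certificate. Otherwise, increase $\ell$ by one and return to step 1.
\end{enumerate}
An index $h$ is removed from a certificate $\mathcal W$ when $A[u,h]$ or $B[h,v]$ is incremented. We implement this with pointers from the entries, as in Lemma~\ref{lem:bool}. A certificate \emph{expires} when its bit becomes $0$, its set becomes empty, or its session ends. After an increment, we first update the snapshots and the Boolean products. We then run the procedure for all pairs with an expired certificate. At the start we run it for all pairs.

\paragraph{Correctness:}
By the invariant and \eqref{eq:window}, we have $\ell\le\mu+2\Delta$, so the bit in step 1 is defined. Suppose that step 2 is reached and $A[u,h]+B[h,v]\le\ell$ for some $h$. Then $a_h+b_h\le\ell$, so either $h$ is low, or $h$ is close and $\ell\ge\mu$. In the second case, (b) shows that $h$ is uncovered or that $B[h,v]$ has drifted. So $h$ is scanned.

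Hence $\mathcal W$ consists of \emph{all} indices with sum at most $\ell$, and increasing $\ell$ preserves the invariant. Between increments every pair has an unexpired certificate. With (a), this gives $\ell=C[u,v]$.

\paragraph{Running time:}
Computing the markers takes $\Ot(|\Pi|N^2)$ time per epoch, and classifying the indices takes $\Ot(N)$ time per session. Together this is $\Ot(TN^3)=\Ot(N^3D/s)$.

Each Boolean product has $O(\Delta N)$ rows, $O(r\Delta N)$ inner indices and $O(N)$ columns. By Lemma~\ref{lem:bool}, all of them cost
\[
\Ot\big(T\cdot|\Pi|\cdot r\Delta^2\cdot N^3/s^{14}\big)=\Ot(N^3D/s).
\]
The deletions caused by an increment can be found in time $O(|\Pi|r\Delta^2)=\Ot(s^{14})$, which is $\Ot(N^2Ds^{14})$ in total.

All indices in a certificate $\mathcal W$ have sum exactly $\ell$, so $C[u,v]>\ell$ once $\mathcal W$ is empty. Thus step 2 is executed at most twice for each combination of a session and a level visited in it. Each visit is either the first of its session or follows a level increase. So there are $O(TN^2+N^2D)=O(N^2D)$ visits. Low and drifted indices cost $O(N/s)$ per visit, as do the close indices of sessions without a pivot.

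In a session with a pivot, the uncovered close indices are scanned on at most $2\Delta+1$ levels. By \eqref{eq:uncovered}, they cost $\Ot(\Delta TN^3/s^4)=\Ot(N^3D/s)$. Removing indices from certificates costs no more than creating the certificates. This completes the proof.
\end{proof}

\section{Decremental Shortest Paths}

Write $s(N)=\sigma(N)^{c_2}$. Let $E_0$ be the weight matrix of the current graph, with zeros on the diagonal and $\infty$ for missing edges.

\subsection{Exact distances}

\begin{Lem}\label{lem:exact}
For every integer $1\le q\le n$, decremental exact APSP can w.h.p.\ be solved with total update time $\Ot(n^3W/s(q))$ and query time $O(q^2\log^2n)$.
\end{Lem}
\begin{proof}
We use the sampling hierarchy of \cite{BHS02}, and stop it early. Let $k_0=1$ and $k_{i+1}=\lceil3k_i/2\rceil$, and let $I$ be the first index with $k_I\ge n/q$. For $i\le I$, let $H_i$ be a uniformly random vertex set of size $\min\{n,\lceil cn\log n/k_i\rceil\}$, for a large constant $c$. For $i<I$ we maintain
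\[
E_{i+1}[u,v]=\min\Big\{E_i[u,v],\ \min_{h\in H_i}\big(E_i[u,h]+E_i[h,v]\big)\Big\},
\]
where values above $k_{i+1}W$ are replaced by $\infty$. By induction, the entries of $E_i$ never decrease and lie in $\{0,\dots,k_iW,\infty\}$. So Lemma~\ref{lem:minplus} maintains the inner minimum. After a deletion we update the matrices in order of increasing $i$.

To answer a query $(u,v)$, run Dijkstra's algorithm on the complete directed graph on $H_I\cup\{u,v\}$ with weights $E_I$. As $|H_I|=O(q\log n)$, this takes $O(q^2\log^2n)$ time.

\paragraph{Correctness:}
By Lemma~\ref{lem:adaptive}, we may assume that the deletions are fixed. For each version of the graph and each pair at finite distance, fix a shortest path with as few edges as possible. W.h.p., for every $i\le I$, any $\lceil k_i/2\rceil$ consecutive vertices on any of these paths include a vertex of $H_i$.

Clearly $E_i[u,v]\ge d_G(u,v)$. We show by induction on $i$ that equality holds if some shortest $u$-to-$v$ path has at most $k_i$ edges. This is true for $i=0$. For the step, let the fixed path have $\ell\le k_{i+1}$ edges. Its weight is at most $k_{i+1}W$, so it is not affected by the truncation. If $\ell\le k_i$, we are done.

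Otherwise, each vertex in positions $\ell-k_i,\dots,k_i$ splits the path into two shortest paths of at most $k_i$ edges. There are $2k_i-\ell+1\ge k_i/2$ such vertices, so one of them is in $H_i$. The induction hypothesis now gives $E_{i+1}[u,v]=d_G(u,v)$.

Finally, the vertices of $H_I$ cut each fixed path into shortest paths of at most $k_I$ edges, for which $E_I$ is exact. So the query returns $d_G(u,v)$.

\paragraph{Running time:}
For $i<I$ we have $|H_i|\ge q$ and $|H_i|k_i=\Ot(n)$. By Lemma~\ref{lem:minplus}, the $i$-th product costs $\Ot(n^2|H_i|k_iW/s(q))=\Ot(n^3W/s(q))$. The matrices $E_i$ change $O(n^2k_IW)=O(n^3W/q)$ times each, and $q\ge s(q)$. Since $I=O(\log n)$, the bound follows.
\end{proof}

\subsection{Approximate distances}

\begin{Lem}\label{lem:approx}
For $1/n\le\eps\le1$, a matrix of $(1+\eps)$-approximate distances can w.h.p.\ be maintained in total time $\Ot(n^3/(\eps\,s(n)))$.
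\end{Lem}
\begin{proof}
We use repeated squaring with the scaling of Zwick \cite{Zwi02}. Let $L=\lceil\log n\rceil$ and $D=\lceil16L/\eps\rceil$. For a matrix $F$ and $0\le j\le\lceil\log(2nW)\rceil$, let $F^{(j)}[u,v]$ be $\lceil D\,F[u,v]/2^j\rceil$ if $F[u,v]\le2^j$, and $\infty$ otherwise. Put $F_0=E_0$ and, with an entrywise minimum,
\[
F_{i+1}=\min_j\ \frac{2^j}D\big(F_i^{(j)}\star F_i^{(j)}\big)\qquad(0\le i<L).
\]
The output is $F_L$. It is a function of the current graph, so Lemma~\ref{lem:adaptive} applies.

\paragraph{Correctness:}
We only round up, so $F_i[u,v]\ge d_G(u,v)$, and the diagonal stays zero. We claim that $F_i[u,v]\le(1+4/D)^id_G(u,v)$ if some shortest $u$-to-$v$ path has at most $2^i$ edges. This holds for $i=0$. Note that $(1+4/D)^L\le1+\eps\le2$.

For the step, let $u\ne v$, and split a shortest path of at most $2^{i+1}$ edges at a vertex $h$ into two paths of at most $2^i$ edges. Then $x=F_i[u,h]+F_i[h,v]$ satisfies
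\[
1\le x\le(1+4/D)^id_G(u,v)\le2nW .
\]
Take $j$ with $x\le2^j<2x$. At this scale, rounding the two terms adds at most $2\cdot2^j/D\le4x/D$. This proves the claim, and the case $i=L$ gives the approximation guarantee.

\paragraph{Running time:}
There are $O(\log^2n)$ products. Their factors have nondecreasing entries in $\{0,\dots,D,\infty\}$, so each costs $\Ot(n^3D/s(n))$ by Lemma~\ref{lem:minplus}. A change to an output entry is passed to the next level in $O(\log n)$ time.
\end{proof}

\subsection{Single-source distances}

\begin{Lem}\label{lem:sssp}
In an unweighted graph, the exact distances from a source $x$ can w.h.p.\ be maintained in total time $\Ot(n^3/s(n))$.
\end{Lem}
\begin{proof}
Let $M$ be the adjacency matrix with ones added on the diagonal. Let $X[\ell,v]=[\![d_G(x,v)\le\ell]\!]$ for $0\le\ell<n$. Then row $\ell+1$ of $X$ equals row $\ell$ of the Boolean product $XM$. Initialize $X$ by a breadth-first search, and maintain $XM$ by Lemma~\ref{lem:bool}.

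An edge deletion is a deletion in $M$. Whenever an entry $(XM)[\ell,v]$ with $\ell<n-1$ becomes $0$, we delete $X[\ell+1,v]$, and we continue until nothing changes. At that point row $0$ is as before and the recurrence holds again, so $X$ is correct. The distance to $v$ is $n$ minus the number of ones in column $v$ of $X$, or $\infty$ if there are none.
\end{proof}

\subsection{Proofs of the main results}

Apply Lemmas~\ref{lem:exact}, \ref{lem:approx} and~\ref{lem:sssp} with $q=\lceil n^{\eta/3}\rceil$, where we may assume $\eta\le1$. The transitive closure is given by the finite entries in Lemma~\ref{lem:approx} with $\eps=1$.

With the speed-up $2^{c\sqrt{\log N}}$ of Lemma~\ref{lem:whitebox}, both $s(q)$ and $s(n)$ are $\LW$, which absorbs the logarithmic factors. This proves Theorems~\ref{thm:exact} and~\ref{thm:explicit}. With the cell-probe speed-up of the same lemma, both are $n^{\Omega(1)}$, which proves Corollary~\ref{cor:cell}. In the same way, Lemma~\ref{lem:blackbox} gives the forward direction of Theorem~\ref{thm:equiv}.

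For completeness, we recall the proof of the converse \cite{RZ04,HKNS15}. Given an OMv matrix $M$, create vertices $a_t$, $x_j$ and $y_i$ for $t,j,i\in[n]$. Add all edges $(a_t,x_j)$, and add $(x_j,y_i)$ whenever $M[i,j]=1$. When the $t$-th vector $w$ arrives, delete $(a_t,x_j)$ for all $j$ with $w_j=0$. Now $(Mw)_i=1$ exactly when $a_t$ reaches $y_i$, which a query to any of the three all-pairs problems decides.

For SSSP, also add the path $a_1\to\dots\to a_n$ and take $a_1$ as the source. At the end of round $t$, delete the remaining edges $(a_t,x_j)$. Then, in round $t$, we have $(Mw)_i=1$ exactly when $d_G(a_1,y_i)=t+1$. Both constructions use $3n$ vertices and $n^2$ queries, so they solve OMv in time $O(n^{3-\delta})$. This completes the proof of Theorem~\ref{thm:equiv}.

\appendix

\section{Related Work}\label{sec:related}

\paragraph{Approximate distances from one source.}
Interior point methods have led to almost-linear total update time for a single pair under deletions \cite{BCK24}, for a single source under insertions \cite{Liu25}, and for a single source under deletions \cite{CLMW26}. These results maintain approximate distances. Conditional lower bounds for the exact problem with large weights are given in \cite{SVXY24}.

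\paragraph{Fully dynamic distances.}
Demetrescu and Italiano \cite{DI04} maintain exact APSP in $\Ot(n^2)$ amortized time per update. Algebraic methods give other trade-offs between update and query time; see \cite{KS23} and the references there. These data structures spend superlinear time per update, so they exceed $n^3$ when all edges of a dense graph are deleted.

\paragraph{Static APSP.}
Williams \cite{Wil14} saved a factor $\LW$ for static weighted APSP. Alman and Vassilevska Williams \cite{AV26} recently gave a truly subcubic algorithm, and also refuted ``hinted'' variants of the OMv conjecture for thin hints. Their result does not cover OMv itself, and we do not use it.

\end{document}
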